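\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\proof}{{\sc Proof.} \quad}
\newcommand{\proofc}{{\sc Proof} \ }
\newcommand{\qed}{\hfill$\Box$ \vskip.2cm}
\newcommand{\be}{\begin{equation}\label}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\diag}{\mathop{\rm diag}}
\newcommand{\abs}{\\[5pt]}

\begin{document}
\title{Self-similar collapse of convex curves\\ moving by small powers of their curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider closed convex plane curves moving with normal speed $k^\alpha$, where $k$ is the curvature and $0<\alpha<1/3$. Such curves shrink to points, but generically they become infinitely elongated. We prove that all solutions which do not become homothetic have the same asymptotic shape, and that their length and width obey two power laws whose exponents depend only on $\alpha$. This yields the exact blow-up rate of the curvature. The shape and the exponents are those of a self-similar solution of the second kind of a super-fast diffusion equation.
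\end{abstract}

\section{Introduction}

Describing a convex curve shortly before it disappears is one of the basic tasks in the theory of curvature flows. Let $K_t\subset\R^2$ be convex bodies whose boundaries are smooth, have positive curvature $k$, and move with inward normal velocity
\be{flow}
 V=k^\alpha,\qquad \alpha>0 .
\ee
The solution exists on a maximal interval $[0,T)$ and shrinks to a point (\cite{Chow}, \cite{A98}), which we take as the origin. After magnification it converges to a circle if $\alpha>1/3$ (\cite{GH} for $\alpha=1$; \cite{A98}, \cite{A03} in general), and to an ellipse if $\alpha=1/3$ (\cite{ST}, \cite{A96}). The analogous results in higher dimensions were completed in \cite{BCD}.\abs
The range $0<\alpha<1/3$ is different. If the isoperimetric ratio remains bounded, then the magnified curves converge smoothly to a homothetically shrinking curve, and these curves have been classified. Generically, however, the isoperimetric ratio tends to infinity. These results are due to Andrews (\cite{A98}, \cite{A02}, \cite{A03}; see the summary in \cite[Theorem~1]{LPT}). Ancient solutions in this range are studied in \cite{CS}. To our knowledge, neither the shape of the degenerating curves nor the rate of their collapse has been determined.\abs
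In terms of the angle $\theta$ of the outer normal, $u:=k^\alpha$ satisfies
\be{pde}
 u_t=\alpha u^p(u_{\theta\theta}+u),\qquad p:=1+\frac1\alpha ,
\ee
and the question concerns blow-up of type II, that is, faster than $(T-t)^{-1/p}$. For $p=2$ and curves with loops, such singularities were analysed in \cite{An91}, and their rate was found for a symmetric class in \cite{AV}. For $p\ge2$, Lin, Poon and Tsai \cite{LPT} proved that $(T-t)\max u\to0$, obtained a cosine profile in a symmetric case, and singled out the type II rate as unknown. Bounds for symmetric solutions are given in \cite{Poon}, and recent work on type II singularities of related nonlocal flows can be found in \cite{YW}. Embedded curves exhibit type II blow-up only when $p>4$. Here we solve the problem for all of them, without any assumption of symmetry or monotonicity.\abs
{\bf Main results: A self-similar solution of the limit equation.}\quad
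Throughout the paper,
\[
 0<\alpha<\frac13,\qquad q:=\frac1\alpha,\qquad \kappa:=\frac{2\alpha}{1-\alpha}.
\]
The upper half of a long and thin curve is a graph which approximately solves $f_t=-(-f_{xx})^\alpha$. For the support function $h$ of the whole curve, this equation reads
\be{limit}
 h_{\theta\theta}+h=|\sin\theta|^{q-3}(-h_t)^{-q}.
\ee
Where $\sin\theta>0$, the function $U:=-h_t/\sin\theta$ of $\eta:=\cot\theta$ and $t$ then satisfies $U_t=\alpha U^pU_{\eta\eta}$. Thus $U^{-q}$ solves the super-fast diffusion equation with exponent $-\alpha$. The scaling of (\ref{limit}) leaves one similarity exponent free, and the requirement that the two halves of the curve meet selects it.

\begin{prop}\label{prop1}
 There is exactly one number $b\in(\frac12,\frac1{1+\alpha})$ such that, with $a:=\frac{1-2\alpha b}{1-\alpha}$, the problem
 \be{profile}
 \left\{\begin{array}{l}
 -F''=(aF-b\xi F')^q,\qquad |\xi|<1,\\[1mm]
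 F(\pm1)=0,\qquad F'(\xi)\to\mp\infty\quad\mbox{as }\xi\to\pm1,
 \end{array}\right.
 \ee
 has an even concave solution $F\in C^0([-1,1])\cap C^2((-1,1))$. This solution is unique.
\end{prop}
Note that $b<\frac1{1+\alpha}<a<1$. We put
\[
 K^\star:=\{(x,y):\ |x|\le1,\ |y|\le F(x)\},\qquad D(t):=\diag(|t|^b,|t|^a),
\]
and introduce the group
\[
 G:=\left\{\begin{pmatrix}\mu&0\\ c&\mu^{-\kappa}\end{pmatrix}:\ \mu>0,\ c\in\R\right\}.
\]
For $g\in G$ the bodies $gD(t)K^\star$, $t<0$, evolve according to (\ref{limit}). The central step of our analysis is the following converse.

\begin{theo}\label{theo2}
 Let $h\in C^{2,1}(S^1\times(-\infty,0))$ be a solution of (\ref{limit}) which is smooth where $\sin\theta\ne0$. Suppose that $-h_t$ is positive and nondecreasing in $t$, and that $h\to0$ as $t\nearrow0$. Then there is $g\in G$ such that $h(\cdot,t)$ is the support function of $gD(t)K^\star$ for all $t<0$.
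\end{theo}
{\bf Main results: Asymptotic shape and blow-up rate for (\ref{flow}).}\quad
For the original flow we obtain a complete alternative.

\begin{theo}\label{theo3}
 There is $\delta=\delta(\alpha)>0$ such that every solution of (\ref{flow}) as above has exactly one of the following properties.\abs
 (i) \ The function $(T-t)^{\frac1{1+\alpha}}\max k$ is bounded, and $(T-t)^{-\frac1{1+\alpha}}\partial K_t$ converges smoothly to a homothetically shrinking curve.\abs
 (ii) \ After a rotation, there is $\mu>0$ such that
 \be{shape}
 \diag\Big(\mu(T-t)^b,\ \mu^{-\kappa}(T-t)^a\Big)^{-1}K_t\to K^\star\qquad\mbox{as }t\nearrow T,
 \ee
 the Hausdorff distance being $O((T-t)^\delta)$, and
 \be{cos}
 (T-t)^{1-b}\,k^\alpha(\theta,t)\to b\mu|\cos\theta|\qquad\mbox{uniformly in $\theta$.}
 \ee
 In particular, $\max k\sim(b\mu)^{1/\alpha}(T-t)^{-(1-b)/\alpha}$.
\end{theo}

\begin{rem}
 By Andrews' theorem, (ii) is the generic case. In it the isoperimetric ratio behaves like a multiple of $(T-t)^{b-a}$. Apart from the time and place of extinction, the asymptotics remember only a direction and the number $\mu$, and by scaling every $\mu>0$ occurs. We know of no closed formula for $b$. Curves with self-intersections are not treated here.
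\end{rem}
Our strategy is taken from the work of Fila and Winkler \cite{FW} on $U_t=U^p\Delta U$. They use the semi-convexity estimate $U_t\ge-U/(pt)$ as an elliptic inequality at a fixed time, and they obtain sharp rates by comparison with a family of self-similar solutions constructed from an initial value problem. We use both ideas. In \cite{FW} the exponent is dictated by the data, and the solutions to be compared are ordered. Two curves with the same extinction time are not ordered, so we count intersections instead, in the tradition of \cite{Mat}, \cite{An88}, \cite{Gal}. The last step, from convergence to an exact power law, adapts the method of Allard and Almgren \cite{AA} for integrable Jacobi fields.\abs
Section~2 derives estimates from semi-convexity, and Section~3 constructs the self-similar solution. Theorem~\ref{theo2} and Proposition~\ref{prop1} are proved in Section~4. Section~5 establishes convergence of the shape, and Section~6 completes the proof of Theorem~\ref{theo3}.

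\section{Anisotropic rescaling and semi-convexity}

From now on time is shifted so that the solution of (\ref{flow}) lives on $[-T,0)$. We write $\nu=(\cos\theta,\sin\theta)$ and denote derivatives in $\theta$ by primes. Functions on $S^1$ are identified with their positively $1$-homogeneous extensions to $\R^2$. The angles $0$ and $\pi$ are called {\em poles}, and $B_r$ is the closed disc of radius $r$ about the origin.

For $\eps\in[0,1]$ we consider
\be{P}
 \rho:=h''+h=\sigma_\eps u^{-q},\qquad u:=-h_t>0,\qquad
 \sigma_\eps:=(\sin^2\theta+\eps^2\cos^2\theta)^{\frac{q-3}2}.
\ee
This is (\ref{flow}) for $\eps=1$ and (\ref{limit}) for $\eps=0$. Solutions are understood to be of class $C^{2,1}$ and smooth off the poles. Then $h(\cdot,t)$ is the support function of a strictly convex body $K_t$, whose boundary consists of two {\em tips} joined by two smooth graphs. The upper graph $y=f(x,t)$, and the negative of the lower one, satisfy
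\be{graph}
 f_t=-(1+\eps^2f_x^2)^{\frac{1-3\alpha}2}(-f_{xx})^\alpha .
\ee
For $L,W>0$ and a matrix $\Phi$ as specified below, we define a transformation by
\[
 \widehat K_t:=\Phi^{-1}K_{\lambda t},\qquad \lambda=\lambda(\Phi):=L^{2\alpha}W^{1-\alpha}.
\]
From (\ref{graph}) one reads off the following.
\begin{itemize}
\item[(T1)] If $\Phi=R\diag(L,W)$ with a rotation $R$ and $L\ge W$, then solutions with $\eps=1$ are mapped to solutions with $\eps=W/L$.
\item[(T2)] If $\Phi$ is lower triangular with diagonal entries $L,W$, then solutions with $\eps=0$ are mapped to solutions with $\eps=0$.
\end{itemize}
Every ellipse centred at the origin is $\Phi B_1$ with $\Phi$ of either type. The group $G$ consists of the matrices in (T2) with $\lambda=1$.

We call a solution on $(t_0,0)$ {\em admissible} if $h\to0$ as $t\nearrow0$ and $(t-t_0)^{1/p}u$ is nondecreasing in $t$. For $t_0=-\infty$ the latter means that $u$ is nondecreasing. Let $\A$ be the set of admissible solutions with $\eps=0$ and $t_0=-\infty$; these are the functions in Theorem~\ref{theo2}.

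The solution of (\ref{flow}) is admissible with $t_0=-T$. This is the usual semi-convexity estimate (\cite{BC}; cf.~\cite[Section~3.2]{FW}): in the original time variable, one compares the solutions $u(\theta,t)$ and $su(\theta,s^pt)$, $s>1$, of (\ref{pde}). Since $\widehat h(\nu,t)=h(\Phi^{-\top}\nu,\lambda t)$, both (T1) and (T2) preserve admissibility and the range of the quotient $|t|u/h$.

\subsection{Two-sided estimates}
We first turn semi-convexity into information at a fixed time.

\begin{lem}\label{lem1}
 Let $h$ be admissible and $t\ge t_0/2$. Then, at time $t$,
 \[
 |t|u\le2h\qquad\mbox{and}\qquad |t|\,\|u'\|_{L^\infty}\le12\pi\|h\|_{L^\infty}.
 \]
\end{lem}
\proof
 We have $u(\cdot,s)\ge\frac12u(\cdot,t)$ for $s\in(t,0)$, and $h(\cdot,t)=\int_t^0u(\cdot,s)ds$. This gives the first claim. As $t-t_0\ge|t|$ and $q<p$, semi-convexity also implies that $\rho(\cdot,t+s)\le(1+s/|t|)\rho(\cdot,t)$ for $0<s<|t|$. Dividing by $s$ and letting $s\searrow0$, we obtain
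 \[
 u''+u\ge-\rho/|t|
 \]
 in the sense of distributions on $S^1$. Hence $u''$ is a measure with mean zero and total variation at most $2\int(u+\rho/|t|)$. Since $\int\rho=\int h$, the second claim follows.
\qed
The Lipschitz bound prevents $u$ from becoming small, uniformly in $\eps$.

\begin{lem}\label{lem2}
 There is $\Lambda=\Lambda(\alpha)$ with the following property. If $h$ is admissible with $\eps=1$ or $\eps=0$, and $t\ge t_0/2$, then
 \be{ratio}
 \Lambda^{-1}h\le|t|u\le2h ,
 \ee
 and there is $\Phi$ as in (T1) or (T2), respectively, such that
 \be{john}
 \lambda(\Phi)=|t|\qquad\mbox{and}\qquad B_{1/\Lambda}\subset\Phi^{-1}K_t\subset B_\Lambda .
 \ee
\end{lem}
\proof
 By John's theorem and a transformation, we reach an admissible solution with some $\eps\in[0,1]$ and a time $t\ge t_0/2$ at which $X_0+B_1\subset K_t\subset X_0+B_2$ for some point $X_0$. We claim that
 \be{life}
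 1/2\le|t|\le7 .
 \ee
 At a minimum point of $h-X_0\cdot\nu$, with minimal value $r>0$, we have $\rho\ge r$ and thus $u\le r^{-\alpha}$. Hence $dr/dt\ge-r^{-\alpha}$, and $r$ needs at least the time $1/(1+\alpha)$ to vanish. Next, in coordinates centred at $X_0$, the body $K_{t+s}$ stays below the parabola $y=7-x^2-s$. Indeed, a first contact cannot occur at a tip, and elsewhere it would give $-f_{xx}\ge2$ and $f_t\ge-1$, contrary to (\ref{graph}). Likewise $K_{t+s}$ stays above the reflected parabola. So $s\le7$, and (\ref{life}) follows.

 Since $0\in K_t$, we have $h\le4$ at time $t$. Lemma~\ref{lem1} therefore gives $|u'|\le C$, and
 \[
 \int|\sin\theta|^{q-3}u^{-q}\le\int\rho\le8\pi .
 \]
 If $\min u=d\le1$, then $u\le Cd$ on an arc of length $d$, on half of which $|\sin\theta|\ge d/8$. The integral on the left is then at least $cd^{-2}$. Thus $u\ge c$, and $h\ge c$ by Lemma~\ref{lem1}, with constants $c>0$ depending only on $\alpha$. This proves (\ref{ratio}). It also proves (\ref{john}), once we multiply the matrix used above by a factor which by (\ref{life}) is bounded above and below.
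\qed

\begin{lem}\label{lem3}
 Let $(h_n)$ be either a sequence in $\A$, or a sequence of images of the solution of (\ref{flow}) under (T1) with $\eps_n\to0$ and $\lambda_n\to0$. Suppose that the functions $h_n(\cdot,-1)$ lie between two positive constants. Then a subsequence converges in $C^{2,1}_{loc}(S^1\times(-\infty,0))$ to an element of $\A$.
\end{lem}
\proof
 On any compact time interval, (\ref{ratio}) holds for large $n$. So $h_n$ and $u_n$ are bounded above and below there, and $u_n'$ is bounded by Lemma~\ref{lem1}. Off the poles, $u_n$ solves the locally uniformly parabolic equation $u_t=\alpha\sigma_{\eps_n}^{-1}u^p(u''+u)$. By interior estimates (\cite{LSU}), a subsequence converges smoothly there. The bound on $u_n'$ makes the convergence locally uniform up to the poles, and (\ref{P}) gives convergence of $h_n''$. The limit $u$ is nondecreasing in $t$. Finally, (\ref{ratio}) yields $h(\cdot,t)\le|t|^{1/\Lambda}h(\cdot,-1)$ for $-1<t<0$.
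\qed

\subsection{A dichotomy}
A well-known monotone functional (cf.~\cite{A98}) excludes oscillation between round and thin shapes.

\begin{lem}\label{lem4}
 For the solution of (\ref{flow}), let $L\ge W$ be the numbers belonging to (\ref{john}). Then either $L/W\to\infty$ as $t\nearrow0$, or Theorem~\ref{theo3}~(i) holds.
\end{lem}
\proof
 Put $r:=((1+\alpha)|t|)^{1/(1+\alpha)}$, $\bar h:=h/r$ and $v:=r^\alpha u$. Then $\bar h''+\bar h=v^{-q}$ and $r^{1+\alpha}\bar h_t=\bar h-v$. Therefore
 \[
 J:=\frac12\int\bar h(\bar h''+\bar h)+\frac1{q-1}\int\bar h^{1-q}
 \]
 satisfies
 \[
 r^{1+\alpha}\frac{dJ}{dt}=\int(v^{-q}-\bar h^{-q})(\bar h-v)\ge0 .
 \]
 By (\ref{ratio}), both terms of $J$ are comparable with $|K_t|/r^2$. By (\ref{john}), this is comparable with $(L/W)^{(1-3\alpha)/(1+\alpha)}$. Hence $L/W$ either tends to infinity or is bounded. In the latter case $\bar h$ and $v$ are bounded, and so is the isoperimetric ratio. The convergence in (i) is then the result of Andrews recalled in the introduction.
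\qed

\section{A self-similar solution of the limit equation}

We construct the profile by shooting with respect to $\gamma=b/a$. Let $\varphi$ solve
\be{ivp}
 -\varphi''=(\varphi-\gamma\xi\varphi')^q,\qquad\varphi(0)=1,\quad\varphi'(0)=0,
\ee
on its maximal interval $[0,Y)$, where primes now refer to $\xi$. Then $V:=\varphi-\gamma\xi\varphi'$ and $P:=-\varphi'$ satisfy
\be{VP}
 P'=V^q,\qquad V'=\gamma\xi V^q-(1-\gamma)P .
\ee

\begin{lem}\label{lem5}
 For $\gamma\in(\frac12,1]$ the number $Y$ is finite, $V$ is increasing, and $P\to\infty$ as $\xi\nearrow Y$. The limit $\Theta(\gamma):=\lim_{\xi\nearrow Y}\varphi(\xi)$ is finite, and $\Theta$ has a zero in $(\frac12,1)$.
\end{lem}
\proof
 We have $V'(0)=0$ and $V''(0)=2\gamma-1>0$. As long as $V$ increases, $P\le\xi V^q$, so that
 \be{Vp}
 (2\gamma-1)\xi V^q\le V'\le\gamma\xi V^q .
 \ee
 Hence (\ref{Vp}) holds throughout, $Y$ is finite and $V\to\infty$. Since $V'\le YP'$, also $P\to\infty$.

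 Fix $\gamma_0\in(\frac12,1]$ and $\xi_0\in(0,Y(\gamma_0))$. For $\gamma$ near $\gamma_0$ and $\xi\ge\xi_0$, (\ref{Vp}) gives $P'=V^q\le CV'$, and so $P\le CV$. Consequently
 \[
 \int_\xi^YP\le C\int_\xi^YV^{1-q}V'\le CV(\xi)^{2-q},
 \]
 with constants independent of $\gamma$. Thus $\Theta$ is finite. Taking $\xi$ close to $Y(\gamma_0)$ and using continuous dependence on $[0,\xi]$, we see that $\Theta$ is continuous.

 For $\gamma=\frac12$ the solution is $1-\xi^2/2$. So for $\gamma$ slightly larger than $\frac12$ we have $Y>2$ and $\Theta(\gamma)<\varphi(2)<0$. For $\gamma=1$ put $r:=1/(q-1)<\frac12$. Then $Y^2=2r$ and $V^q=(1-\xi^2/Y^2)^{-1-r}$, whence
 \[
 \Theta(1)=1-2r\int_0^1\frac{1-s}{(1-s^2)^{1+r}}\,ds>1-\int_0^1\frac{1-s}{(1-s^2)^{3/2}}\,ds=0 .
 \]
 The intermediate value theorem completes the proof.
\qed
We fix a zero $\gamma\in(\frac12,1)$ of $\Theta$ and define $a,b$ by $b=\gamma a$ and $(1-\alpha)a+2\alpha b=1$. The even extension of
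\be{Fdef}
 F(\xi):=(Y^{2\alpha}/a)^{\frac1{1-\alpha}}\,\varphi(Y\xi)
\ee
then solves (\ref{profile}), and $\frac12<b<\frac1{1+\alpha}$. Conversely, scaling shows that every pair $(b,F)$ as in Proposition~\ref{prop1} arises in this way from a zero of $\Theta$ in $(\frac12,1)$.

Until uniqueness has been proved, $K^\star$ and $D(t)$ refer to the chosen zero. We denote the support functions of $K^\star$, $D(t)K^\star$ and $gD(t)K^\star$ by $H$, $h^\star(\cdot,t)$ and $h_g^\star(\cdot,t)$.

\begin{lem}\label{lem6}
 For every $g\in G$ we have $h_g^\star\in\A$.
\end{lem}
\proof
 By (T2) it suffices to consider $h^\star$. The function $|t|^aF(x/|t|^b)$ solves (\ref{graph}) with $\eps=0$, so that $h^\star$ satisfies (\ref{P}) off the poles. As $K^\star$ is strictly convex, $H\in C^1(S^1)$. Let $(x(\theta),y(\theta))$ be the point of $\partial K^\star$ with normal $\nu$. Then
 \be{ustar}
 u^\star(\theta,-1)=b\,x(\theta)\cos\theta+a\,y(\theta)\sin\theta ,
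 \ee
 which is continuous and positive. Hence $h^\star\in C^{2,1}$, and (\ref{P}) holds everywhere.

 Off the poles, $u^\star_t$ has the sign of $(u^\star)''+u^\star$. Up to positive constants, $u^\star/|\sin\theta|$ and $\cot\theta$ correspond to $V$ and $\pm P$ at $t=-1$. So this sign is that of $d^2V/dP^2$. By (\ref{VP}),
 \[
 \frac d{d\xi}\,\frac{dV}{dP}=2\gamma-1+(1-\gamma)qPV'V^{-q-1}>0 .
 \]
 Thus $u^\star$ is nondecreasing in $t$.
\qed

\section{Intersection comparison. Proof of Theorem~\ref{theo2}}

\subsection{Sign changes near the poles}
The difference $w=h-\tilde h$ of two solutions of (\ref{limit}) satisfies
\be{lin}
 m\sigma_0w_t=w''+w,\qquad m:=q\int_0^1\big(su+(1-s)\tilde u\big)^{-q-1}ds>0 .
\ee
Let $Z[w]$ be the number of sign changes of $w$ around $S^1$. It is even or infinite, and it is lower semicontinuous under uniform convergence. It does not change when the same invertible linear map is applied to both bodies.

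Because (\ref{lin}) is singular at the poles, the classical theory needs a supplement. If $\eps\in[0,1]$ and $m\ge m_0>0$, then for $M$ large, depending only on $m_0$ and $\alpha$,
\be{bar}
 \overline w:=e^{Mt}(2+\cos2\theta)\qquad\mbox{satisfies}\qquad m\sigma_\eps\overline w_t-\overline w''-\overline w\ge\tfrac12e^{Mt}.
\ee
Indeed, $-\overline w''-\overline w=e^{Mt}(3\cos2\theta-2)$, and $\sigma_\eps$ is bounded below where $\cos2\theta\le5/6$.

\begin{lem}\label{lem7}
 Let $w$ be the difference of two solutions of (\ref{limit}) on an open time interval $I$.\abs
 (i) \ $Z[w(\cdot,t)]$ is nonincreasing. The same holds for the number of sign changes on a closed arc, as long as $w\ne0$ at its endpoints. If $w$ vanishes identically at some time, it does so at all later times.\abs
 (ii) \ If $Z[w(\cdot,t)]$ is finite for all $t\in I$ and $w\not\equiv0$, then at some $t\in I$ all zeros of $w(\cdot,t)$ are simple.
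\end{lem}
\proof
 (i) Let $[t_1,t_2]\subset I$. By (\ref{bar}), $w/\overline w$ has no positive local maximum and no negative local minimum in $S^1\times(t_1,t_2]$. So every component of $\{w\ne0\}$ in $S^1\times[t_1,t_2]$ meets $\{t=t_1\}$. This gives the last claim, and the others follow from the usual argument based on the Jordan curve theorem (\cite{Mat}).

 (ii) Off the poles, (\ref{lin}) is a regular parabolic equation with smooth coefficients. We shall shrink $I$ several times. First we arrange that $w(\theta_1,\cdot)\ne0$ in $I$ for some $\theta_1$ which is not a pole, say $\theta_1\in(0,\pi)$.

 The closed sets $\{t:\pm w(\cdot,t)\ge0\mbox{ on }[0,1/n]\}$ cover $I$, and similarly on the other three sides of the poles. By Baire's theorem we may assume that $w$ does not change sign in any of the four rectangles $Q=J\times I$, where $J$ is an open arc of small length $d$ ending at a pole. By the strong maximum principle we may further assume that in each $Q$ either $w\equiv0$ or $w$ has no zero. The first case is impossible in the two rectangles contained in $(0,\pi)\times I$: by unique continuation (\cite{Miz}), $w$ would vanish in all of $(0,\pi)\times I$.

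 We next prove a boundary point lemma at the poles. Suppose, say, that $w>0$ in $(0,d)\times I$, and let $[t_1-s,t_1]\subset I$. In $[0,d_1]\times[t_1-s,t_1]$ consider
 \[
 \underline w:=c\Big(\theta+\frac{\theta^2}{d_1}-\frac{2d_1(t_1-t)}{s}\Big).
 \]
 For small $d_1<d$ we have $m\sigma_0\underline w_t<\underline w''$, whereas $m\sigma_0w_t\ge w''$. For small $c>0$ we have $\underline w\le w$ on the parabolic boundary. Hence $w(\theta,t_1)\ge c\theta$ on $[0,d_1]$.

 It follows that for $t\in I$ neither pole is a multiple zero. In particular, $w\equiv0$ is also impossible in the two remaining rectangles. Finally, we apply Angenent's theorem \cite{An88} on $[d/2,\pi-d/2]$ and on the opposite arc, at whose endpoints $w\ne0$. It states that the number of zeros there is finite and nonincreasing, and that it drops whenever a multiple zero occurs. So at some time all zeros are simple.
\qed

\subsection{Intersections with the self-similar family}
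Solutions which vanish at the same time and place cannot cross only twice.

\begin{lem}\label{lem8}
 Let $h\in\A$, $g\in G$ and $t_1<0$. If all zeros of $(h-h_g^\star)(\cdot,t_1)$ are simple, then there are at least four of them.
\end{lem}
\proof
 Suppose that there are at most two. Then for all $(\tilde g,s,X)\in G\times\R\times\R^2$ close to $(g,0,0)$ the same is true of
 \[
 w(\theta,t):=h(\theta,t)-h_{\tilde g}^\star(\theta,t+s)-X\cdot\nu .
 \]
 This is a difference of two solutions, so $Z[w(\cdot,t)]\le2$ for $t_1\le t<\min\{0,-s\}$. At most one $\tilde g$ satisfies $h=h^\star_{\tilde g}$ for all times near $0$, and we fix a different $\tilde g$ close to $g$.

 For $t_2\in(t_1,0)$ choose $s<-t_2$ such that $\int w(\cdot,t_2)=0$, and then $X$ such that $\int w(\cdot,t_2)\nu=0$. Both solutions tend to zero as $t\nearrow0$, so $(s,X)\to(0,0)$ as $t_2\nearrow0$. For $t_2$ near $0$, therefore, $w(\cdot,t_2)$ has at most two sign changes and is orthogonal to $1$, $\cos\theta$ and $\sin\theta$. Testing with a nontrivial combination of these functions which has the same sign pattern, we find that $w(\cdot,t_2)\equiv0$. By Lemma~\ref{lem7}~(i), $w$ vanishes at all later times. Comparing the times and places of extinction gives $s=0$ and $X=0$, contrary to the choice of $\tilde g$.
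\qed
On the other hand, remote members of the family cross a given body at most four times.

\begin{lem}\label{lem9}
 There is a compact set $G_0\subset G$ with the following property. If $h$ is the support function of a strictly convex body between $B_{1/\Lambda}$ and $B_\Lambda$, and $g\in G\setminus G_0$, then $Z[h-h_g^\star(\cdot,-1)]\le4$.
\end{lem}
\proof
 Let $s_1\ge s_2$ be the singular values of $g$. As $g$ leaves all compact subsets of $G$, we have $s_1\to\infty$ and $s_2\to0$. Along sequences with $\mu\to0$ or $\mu\to\infty$ this follows from the eigenvalues $\mu$ and $\mu^{-\kappa}$. Along sequences with $\mu$ bounded above and below it follows from $|c|\to\infty$ and $s_1s_2=\mu^{1-\kappa}$.

 Rotate both bodies so that the long axis of the ellipse $gB_1$ is horizontal. Then $gK^\star\subset\{|y|\le Cs_2\}$, and its support function $\tilde h$ satisfies $\tilde h\ge c_1s_1|\cos\theta|$ with $c_1>0$. Let $\theta$ be a zero of $h-\tilde h$, and let $(x,y)$ be the point of $\partial(gK^\star)$ with this normal. Then $|\cos\theta|\le C/s_1$, and for remote $g$,
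 \[
 x\cos\theta=h(\theta)-y\sin\theta\ge\frac1{2\Lambda}.
 \]
 Hence $|x|\ge c_2s_1$, and $\tilde h'(\theta)=-x\sin\theta+y\cos\theta$ exceeds $\Lambda\ge|h'|$ in modulus. Its sign is opposite to that of $\sin\theta\cos\theta\neq0$. So all zeros lie in the open quadrants, and each quadrant contains at most one.
\qed
For ancient solutions, going back in time removes the restriction on $g$.

\begin{lem}\label{lem10}
 If $h\in\A$, then $Z[(h-h^\star_g)(\cdot,t)]\le4$ for all $g\in G$ and $t<0$.
\end{lem}
\proof
 The sets
 \[
 E(t):=\{g\in G:\ Z[(h-h_g^\star)(\cdot,t)]\ge6\}
 \]
 are open, and by Lemma~\ref{lem7} they grow as $t$ decreases. Suppose that $E(t_1)\ne\emptyset$. After applying an element of $G$ to $h$, we may assume that $E(t_1)$ contains the identity.

 For $t\le t_1$ let $\Phi_t$ be as in (\ref{john}). If $g\in E(t)$, then $\Phi_t^{-1}gD(t)$ belongs to $G$, and hence to $G_0$ by Lemma~\ref{lem9}. In particular $\Phi_t^{-1}D(t)\in G_0$. Thus the bodies $D(t)^{-1}K_t$, $t\le t_1$, lie between two fixed discs about the origin, and
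 \be{conj}
 D(t)^{-1}gD(t)\in G_0^{-1}G_0\qquad\mbox{for all }g\in E(t).
 \ee
 Conjugation by $D(t)$ does not change the entry $\mu=\mu(g)$. So the infimum $\mu^-$ and the supremum $\mu^+$ of $\mu$ over $E:=\bigcup_tE(t)$ are positive and finite. As $E$ is open, $\mu^-<\mu^+$, and neither value is attained in $E$.

 Choose $t_n\to-\infty$ and $g_n^\pm\in E(t_n)$ with $\mu(g_n^\pm)\to\mu^\pm$. Let $h_n$ be the image of $h$ under (T2) with $\Phi=D(t_n)$. This transformation takes $h_g^\star$ to $h^\star_{\tilde g}$, where $\tilde g=D(t_n)^{-1}gD(t_n)$. By Lemma~\ref{lem3} and (\ref{conj}), along a subsequence $h_n\to h_\infty\in\A$ and $\tilde g_n^\pm\to g^\pm$, with $\mu(g^\pm)=\mu^\pm$.

 Since the values $\mu^\pm$ do not occur in $E$, we have $Z[h_n-h^\star_{g^\pm}]\le4$ at all times. The same then holds for $w^\pm:=h_\infty-h^\star_{g^\pm}$. Suppose that $w^+\not\equiv0$ for $t<-1$. By Lemma~\ref{lem7}~(ii), at some $t<-1$ it has only simple zeros, at most four. Then $Z[h_n-h^\star_{\tilde g_n^+}]\le4$ at that time for large $n$. This is impossible, because this number is at least $6$ at time $-1$. Hence $w^+\equiv0$ for $t<-1$, and likewise $w^-\equiv0$. So $g^+=g^-$, which contradicts $\mu^-<\mu^+$.
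\qed
The bounds from Lemmas~\ref{lem8} and \ref{lem10} leave no room for a loss of intersections, and this forces self-similarity.\abs
\proofc of Theorem~\ref{theo2}.\quad
 We first show that no $w=h-h^\star_g$ has a point $(\theta_1,t_1)$ off the poles at which
 \be{double}
 w=w'=0\qquad\mbox{and}\qquad w''\ne0 .
 \ee
 Suppose that this occurs with, say, $w''>0$. Then $w_t>0$ there by (\ref{lin}). So there is a short arc $J$ around $\theta_1$ such that, for $t$ near $t_1$, the function $w$ is positive at the endpoints of $J$, takes negative values in $J$ if $t<t_1$, and is positive on $J$ if $t>t_1$. By Lemma~\ref{lem10} it has at most two sign changes outside $J$ for $t<t_1$. By Lemma~\ref{lem7}~(i), $Z[w]\le2$ shortly after $t_1$. This contradicts Lemma~\ref{lem7}~(ii) and Lemma~\ref{lem8}.

 Now consider the time $-1$. The upper graph of $gK^\star$ is
 \[
 f_g(x)=\mu^{-\kappa}F(x/\mu)+cx/\mu .
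 \]
 Put $\iota(\xi):=F(\xi)-\xi F'(\xi)>0$. The function $\Psi(\xi):=\xi\,\iota(\xi)^{1/\kappa}$ has positive derivative and maps $(-1,1)$ onto $\R$. Let $(x,y,y_1)$ satisfy $j:=y-xy_1>0$. Then there is exactly one $g\in G$ with $f_g(x)=y$ and $f_g'(x)=y_1$, and it depends smoothly on these data. Indeed, since $f_g-xf_g'=\mu^{-\kappa}\iota(x/\mu)$, one has to take
 \[
 \xi=\Psi^{-1}(xj^{1/\kappa}),\qquad\mu=(\iota(\xi)/j)^{1/\kappa},
 \]
 and $c$ is then determined by the slope. Thus the $f_g$ are the solutions of an equation $f''=\mathcal F(x,f,f')$, with $\mathcal F$ smooth on $\{j>0\}$.

 The upper graph $f$ of $K_{-1}$ satisfies $f-xf'>0$, because $h>0$. At each of its points it is therefore tangent to some $f_g$. As (\ref{double}) is excluded, the second derivatives agree as well. So $f$ solves the same differential equation, and $f=f_g$ for a single $g$. The intervals of definition coincide, since both slopes become infinite exactly at the endpoints. In the same way, the lower graph of $K_{-1}$ is that of some $\tilde gK^\star$. The right tips $g(1,0)^\top$ and $\tilde g(1,0)^\top$ coincide, so $\tilde g=g$.

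 By (T2), the argument applies at every time and gives $K_t=g(t)D(t)K^\star$. By the last statement of Lemma~\ref{lem7}~(i), $g(t)$ is constant.
\qed
\proofc of Proposition~\ref{prop1}.\quad
 Existence was shown in Section~3. By Lemma~\ref{lem6}, any other pair $(\tilde b,\tilde F)$ yields an element of $\A$ with $h(0,t)=|t|^{\tilde b}$. Theorem~\ref{theo2} gives $\tilde b=b$. Then $\gamma$ is the same for both pairs, and $\tilde F=F$ by (\ref{ivp}) and (\ref{Fdef}).
\qed

\section{Convergence to the self-similar shape}

In the rest of the paper, $h$ is a solution of (\ref{flow}) for which the first alternative of Lemma~\ref{lem4} holds. For large $\tau$ we define $L=L(\tau)$, $W=W(\tau)$ and $\eps=\eps(\tau)$ by
\[
 L:=h(0,-e^{-\tau}),\qquad L^{2\alpha}W^{1-\alpha}=e^{-\tau},\qquad\eps:=W/L .
\]
Let $h^\tau$ be the support function of
\[
 K^\tau_t:=\diag(L,W)^{-1}K_{e^{-\tau}t}.
\]
These definitions depend on the choice of the $x$-axis, which is made in the next lemma.

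\begin{lem}\label{lem11}
 After a suitable rotation, $h^\tau\to h^\star$ in $C^{2,1}_{loc}(S^1\times(-\infty,0))$ as $\tau\to\infty$, and $\eps(\tau)\le Ce^{-(a-b)\tau/2}$.
\end{lem}
\proof
 Let $X(\tau)$ be a point of maximal modulus in $K_{-e^{-\tau}}$. Define $\tilde W$ and $\tilde\eps$ as above, with $\tilde L:=|X(\tau)|$ in place of $L$. Let $\Phi_\tau=R_\tau\diag(\tilde L,\tilde W)$, where the rotation $R_\tau$ is such that $\Phi_\tau e_1=X(\tau)$, $e_1:=(1,0)^\top$.

 If $\Phi$ is the matrix from (\ref{john}) at time $-e^{-\tau}$, then its singular values are comparable with $\tilde L$ and $\tilde W$. Moreover, its long axis makes an angle $O(\tilde\eps)$ with the line $\R X(\tau)$. Hence $\tilde\eps\to0$, and $\Phi_\tau^{-1}\Phi$ is bounded together with its inverse. So Lemma~\ref{lem3} applies to the images of $h$ under $\Phi_\tau$. By Theorem~\ref{theo2}, every limit is of the form $h_g^\star$. The body $gK^\star$ contains $e_1$ and lies in $\{x\le1\}$. Its right tip $ge_1$ therefore equals $e_1$, so $g$ is the identity. Thus the whole family converges to $h^\star$.

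 For $r\in[0,1]$, the point $\Phi_\tau^{-1}X(\tau+r)$ maximizes $x^2+\tilde\eps(\tau)^2y^2$ over the transformed body at time $-e^{-r}$. Its distance from $\{\pm e^{-br}e_1\}$ thus tends to zero, uniformly in $r$. It follows that
 \[
 \frac{\tilde L(\tau+r)}{\tilde L(\tau)}\to e^{-br},\qquad\frac{\tilde\eps(\tau+r)}{\tilde\eps(\tau)}\to e^{-(a-b)r},
 \]
 and that the angle between $\R X(\tau+r)$ and $\R X(\tau)$ is $o(\tilde\eps(\tau))$. Since $a>b$, we get $\tilde\eps\le Ce^{-(a-b)\tau/2}$. Summing a geometric series, we also see that the lines $\R X(\tau)$ converge, with an error $o(\t\eps(\tau))$ in the angle.

 We take the limit line as the $x$-axis. Then $\diag(\tilde L,\tilde W)^{-1}\Phi_\tau$ approaches $\pm$ the identity, and $L/\tilde L\to1$. As $K^\star=-K^\star$, the claims follow.
\qed

\section{The exact rate. Proof of Theorem~\ref{theo3}}

Lemma~\ref{lem11} still allows a slowly varying factor in $L(\tau)$. To exclude it, we show that the convergence is exponential in $\tau$.

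\subsection{The linearized equation}
The linearization of (\ref{limit}) at $h^\star$ is
\be{jac}
 w''+w=q\sigma_0(u^\star)^{-q-1}w_t .
\ee
We substitute $w(\nu,t)=\phi(D(t)\nu,r)$, $r=-\log|t|$. Since $h^\star$ is invariant under (T2) with $\Phi=D(t)$, the equation for $\phi$ is autonomous, and we may compute it at $t=-1$. There
\[
 w_t=\phi_r-\beta_1\phi'-\beta_0\phi,\qquad\beta_1:=(a-b)\sin\theta\cos\theta,\quad\beta_0:=b\cos^2\theta+a\sin^2\theta .
\]
Put $m_\star:=q\sigma_0u^\star(\cdot,-1)^{-q-1}$ and $\omega:=\exp\int_0^\theta m_\star\beta_1$. The function $\omega$ is periodic and even, because $m_\star\beta_1$ is odd. Then (\ref{jac}) becomes
\be{auto}
 \phi_r=\mathcal L\phi,\qquad\mathcal L\phi:=\frac{(\omega\phi')'+\omega(1+m_\star\beta_0)\phi}{\omega m_\star}.
\ee
The embedding of $H^1(S^1)$ into $C^0(S^1)$ is compact, and $m_\star>0$ almost everywhere. So for every $s>0$ we have $\int\phi^2\le s\int\phi'^2+C_s\int m_\star\phi^2$. Hence $\mathcal L$, with form domain $H^1(S^1)$, is self-adjoint in $L^2(\omega m_\star d\theta)$ and has compact resolvent. Let $\delta_1>0$ be the smallest modulus of its nonzero eigenvalues.

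\begin{lem}\label{lem12}
 If $\mathcal L\phi=0$ on $S^1$ and $\phi(0)=0$, then $\phi\equiv0$.
\end{lem}
\proof
 We differentiate $h^\star+s\sin\theta$ in $s$ and $h^\star_g$ in $c$ and $\mu$. With the notation of (\ref{ustar}), this shows that
 \[
 \sin\theta,\qquad x(\theta)\sin\theta,\qquad\psi:=x(\theta)\cos\theta-\kappa y(\theta)\sin\theta
 \]
 are eigenfunctions of $\mathcal L$ with eigenvalues $a$, $a-b$ and $0$. The computation is classical off the poles, and all three functions belong to $C^1(S^1)$. The first two vanish at the poles and have no zero and one zero, respectively, in $(0,\pi)$. So $a$ and $a-b$ are the first two Dirichlet eigenvalues on $(0,\pi)$. The function $\psi$ is symmetric about $\pi/2$ and decreases strictly on $[0,\pi/2]$ from $1$ to a negative value. It thus has exactly two zeros in $[0,\pi]$.

 Suppose that $\phi\not\equiv0$. The equation is invariant under $\theta\mapsto-\theta$, so $\phi$ is odd and $\phi(\pi)=0$. By Sturm's separation theorem, applied with $\psi$, it has at most one zero in $(0,\pi)$. Hence $0$ is the first or second Dirichlet eigenvalue. This contradicts $a>a-b>0$.
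\qed

\subsection{Exponential convergence}
We introduce
\[
 d(\tau):=\|h^\tau(\cdot,-1)-H\|_{L^\infty},\qquad\ell(\tau):=\log L(\tau)+b\tau .
\]
By Lemma~\ref{lem11}, $d(\tau)\to0$, and there is $\delta=\delta(\alpha)\in(0,\delta_1)$ such that
\be{sig}
 0\le\sigma_{\eps(\tau)}-\sigma_0\le Ce^{-2\delta\tau}.
\ee
The difference $w=h^\tau-h^\star$ satisfies
\be{forced}
 w''+w=m\sigma_\eps w_t+(\sigma_\eps-\sigma_0)(u^\star)^{-q},
\ee
where $m$ is as in (\ref{lin}) and tends to $q(u^\star)^{-q-1}$ locally uniformly. Comparison with multiples of the function $\overline w$ from (\ref{bar}) gives $|w|\le C(d(\tau)+e^{-\delta\tau})$ for $-1\le t\le-1/e$. At $\theta=0$ this shows that, for large $\tau$,
\be{ell}
 |\ell(\tau+r)-\ell(\tau)|\le C\big(d(\tau)+e^{-\delta\tau}\big)\qquad\mbox{for all }r\in[0,1].
\ee

\begin{lem}\label{lem13}
 The function $e^{\delta\tau}d(\tau)$ is bounded as $\tau\to\infty$.
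\end{lem}
\proof
 Otherwise there are $s_j\to\infty$ with $e^{\delta s_j}d(s_j)\to\infty$. Fix a large $\tau_0$, let $\tau_j$ maximize $d(\tau)e^{-\delta|\tau-s_j|}$ over $\tau\ge\tau_0$, and put $d_j:=d(\tau_j)$. Then $e^{\delta\tau_j}d_j\ge e^{\delta s_j}d(s_j)\to\infty$, so that $\tau_j\to\infty$. Moreover,
 \[
 d(\tau_j+r)\le d_je^{\delta|r|}\qquad\mbox{whenever }\tau_j+r\ge\tau_0 .
 \]
 Summing (\ref{ell}), we find that $\Delta:=\ell(\tau_j+r)-\ell(\tau_j)$ satisfies $|\Delta|\le Cd_je^{\delta|r|}$.

 Put $w_j:=(h^{\tau_j}-h^\star)/d_j$, and write $w_j(\nu,t)=\phi_j(D(t)\nu,r)$ with $t=-e^{-r}$. Since
 \[
 D(t)^{-1}K_t^{\tau_j}=\diag(e^\Delta,e^{-\kappa\Delta})\,K_{-1}^{\tau_j+r},
 \]
 there is a constant $C$ such that on each bounded interval of $r$, for large $j$,
 \be{temp}
 |\phi_j(\cdot,r)|\le Ce^{\delta|r|},\qquad\|\phi_j(\cdot,0)\|_{L^\infty}=1,\qquad\phi_j(0,0)=0 .
 \ee

 We next establish compactness. By (\ref{forced}), $w_j''+w_j=m\sigma_\eps\partial_tw_j+f_j$, and by (\ref{sig}) both $f_j$ and $f_j^2/\sigma_\eps$ tend to zero locally uniformly. Let
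 \[
 \mathcal E:=\int(w_j'^2-w_j^2),\qquad\mathcal D:=\int m\sigma_\eps(\partial_tw_j)^2 .
 \]
 Testing with $\partial_tw_j$ and with $w_j$ gives, on compact time intervals,
 \[
 \frac{d\mathcal E}{dt}\le C-\mathcal D\qquad\mbox{and}\qquad|\mathcal E|\le C(1+\sqrt{\mathcal D}).
 \]
 Hence $d\mathcal E/dt\le C-c\,\mathcal E^2$. Together with $\mathcal E\ge-C$, this bounds $\mathcal E$ and $\int\mathcal D\,dt$ on smaller intervals, independently of $j$. So $w_j$ is locally bounded in $L^\infty_tH^1_\theta$, and $\sqrt{\sigma_\eps}\,\partial_tw_j$ is locally bounded in $L^2$. In particular, the $w_j$ are locally equicontinuous. A subsequence converges locally uniformly to a weak solution of (\ref{jac}) which obeys the same bounds.

 The corresponding function $\phi$ solves (\ref{auto}) weakly for all $r\in\R$ and inherits (\ref{temp}). Its coefficient with respect to an eigenfunction with eigenvalue $\zeta$ is a multiple of $e^{\zeta r}$. Because $\delta<\delta_1$, the first part of (\ref{temp}) forces this coefficient to vanish unless $\zeta=0$. Thus $\mathcal L\phi(\cdot,0)=0$. The other two parts of (\ref{temp}) now contradict Lemma~\ref{lem12}.
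\qed
\proofc of Theorem~\ref{theo3}.\quad
 By Lemma~\ref{lem4}, either (i) holds or we are in the situation of Section~5. In the latter case, Lemma~\ref{lem13} and (\ref{ell}) show that $\ell(\tau)=\log\mu+O(e^{-\delta\tau})$ for some $\mu>0$. With $|t|=e^{-\tau}$, this means that
 \[
 L=\mu|t|^b\big(1+O(|t|^\delta)\big),\qquad W=\mu^{-\kappa}|t|^a\big(1+O(|t|^\delta)\big).
 \]
 Together with Lemma~\ref{lem13}, this proves (\ref{shape}) and the error bound. By homogeneity, Lemma~\ref{lem11} and (\ref{ustar}),
 \[
 \frac{|t|\,u(\theta,t)}{L}=u^\tau\big((\cos\theta,\eps\sin\theta),-1\big)\to u^\star\big((\cos\theta,0),-1\big)=b|\cos\theta|
 \]
 uniformly in $\theta$, which is (\ref{cos}). Finally, (i) and (ii) exclude each other, because $(1-b)/\alpha>1/(1+\alpha)$.
\qed

\end{document}
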